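\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dt}{\partial_t}
\newcommand{\ds}{\partial_\sigma}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathfrak H}
\newcommand{\St}{\mathbb S}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Global Weak Solutions to the Three-dimensional Primitive Equations of the Atmosphere and the Ocean without a Rigid Lid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the three-dimensional viscous primitive equations have global weak solutions for large data when the upper boundary is left free. Two cases are covered: a non-isentropic ideal-gas atmosphere with evolving surface pressure, and a stratified ocean with a free surface. Gravity, rotation, topography and vacuum are included, and the horizontal eddy mixing acts along terrain-following surfaces. The solutions satisfy the energy inequality, and they coincide with a regular solution as long as one exists.
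\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The primitive equations without a rigid lid}

Large-scale motions of the atmosphere and the ocean are computed from the primitive equations, in which the vertical momentum equation is reduced to the hydrostatic balance. One of the unknowns is the mass of a vertical column of fluid, that is, the surface pressure in the atmosphere and the depth in the ocean (see, e.g., \cite{Phillips,MB,WP}). Its variations carry the external gravity waves and record the passage of weather systems.

The mathematical theory for large data was built on a simplification, the rigid lid, which freezes this unknown. Lions, Temam and Wang \cite{LTW1,LTW2} constructed global weak solutions for an atmosphere between two fixed pressure levels and for an ocean with a fixed surface. Cao and Titi \cite{CT} proved global well-posedness of strong solutions under a rigid lid. There are also results for models in which the surface pressure is a smoothed deviation from a reference state \cite{LZ}. As Liu and Titi point out in \cite{LT}, the correct domain in pressure coordinates moves with the flow. To our knowledge, it has remained open whether the existence theorems of \cite{LTW1,LTW2} have a counterpart for a stratified fluid without the lid.

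The available results are of two kinds. The first kind requires a short time or data near an equilibrium. It includes \cite{HT,LL} for the free-surface ocean, \cite{LT,Z2} for the isentropic compressible primitive equations, and the recent works \cite{KLLT,Z1} on the heat-conducting equations. The second kind allows large data but no thermodynamics. For density-dependent viscosity, Ersoy, Ngom and Sy \cite{ENS} studied the stability of weak solutions. Wang, Dou and Jiu \cite{WDJ} constructed such solutions for an isothermal model, and Liu and Titi \cite{LTweak} did so for the isentropic model without gravity. For constant viscosity, weak solutions with a height-independent density and adiabatic exponent $\gamma>2$ were recently obtained in \cite{Weak26}, and two-dimensional isothermal strong solutions in \cite{Strong26}.

In this work we construct global weak solutions for large data with a free upper boundary, gravity and an active temperature or density. No diffusion is added to the mass equation, and no drag or artificial pressure is added to the momentum equation. The closest earlier result is \cite{LTweak}. Up to the form of the viscous terms and lower order forces, our system reduces to the one treated there when the stratification is absent.

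We start from the reformulation used in \cite{LT}. There the hydrostatic balance reduces the density to a function of the horizontal variables, the vertical average of the continuity equation evolves this function, and the remainder gives the vertical velocity. For a stratified fluid the density profile is not an explicit function of height, but the same reduction is available in the $\sigma$-coordinate of Phillips \cite{Phillips}. The reduction yields an estimate for the vertical velocity through the Bresch--Desjardins entropy \cite{BD}, as in \cite{ENS,LTweak}. It also places the column mass on a \emph{two-dimensional} domain, where Trudinger's inequality applies.

The new difficulty is a term in the entropy balance which couples the gradients of column mass and temperature. It has no sign, and the dissipation does not control it where the column mass is large. We cancel it there by subtracting a truncated potential energy. The truncation level is of order $\E\log\E$, where $\E$ is the entropy, and this is just low enough for a global bound.

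Our approximating scheme uses the effective velocity of Bresch, Desjardins and Zatorska \cite{BDZ}. A single damping term acting on this velocity takes the place of the regularizations in \cite{VY,LX,LTweak}. We remove it by the renormalization in velocity of Lacroix-Violet and Vasseur \cite{LV}. The comparison with regular solutions uses a relative entropy of the type introduced in \cite{BNV}.

The choice of eddy viscosity matters. We use mass-weighted mixing along $\sigma$-surfaces, a standard closure in terrain-following models (see \cite{MB}). It is not equivalent to a constant viscosity in height coordinates, about which we make no claim. We also do not claim that weak solutions are unique or regular.

Throughout, $\Omega_h$ is a smooth, closed, connected, oriented Riemannian surface with Gauss curvature $K$, for example the sphere or the flat torus. The operators $\nabla$, $\dv$, $\Delta$ are horizontal and covariant, with $(\nabla v)_{ij}=\nabla_jv_i$, and $v^\perp$ is the rotation of $v$ by a right angle. The Coriolis parameter $f$ and the height $Z$ of the ground are smooth functions on $\Omega_h$. Gravity and the gas constant are normalized to one.

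Let $v$ and $W$ be the horizontal and vertical velocities, $p$ the pressure, and $D$ the material derivative. The atmosphere is governed by
\begin{equation}\label{atm}
\begin{cases}
\dt\rho+\dv(\rho v)+\partial_z(\rho W)=0,\qquad \partial_zp=-\rho,\qquad p^{1-\kappa}=\rho\theta,\\
Dv+fv^\perp+\rho^{-1}\nabla p=\mathcal F_v,\qquad D\theta=\mathcal F_\theta,
\end{cases}
\end{equation}
where $\theta$ is the potential temperature and $\kappa=(\gamma-1)/\gamma\in(0,1)$. The ocean is governed by
\begin{equation}\label{oce}
\begin{cases}
\dv v+\partial_zW=0,\qquad \partial_zp=-\theta,\\
Dv+fv^\perp+\nabla p=\mathcal F_v,\qquad D\theta=\mathcal F_\theta,
\end{cases}
\end{equation}
where $\theta$ is the density. In both cases the ground $z=Z$ is impermeable, and the upper boundary is a material surface on which $p=0$. The mixing terms $\mathcal F_v$, $\mathcal F_\theta$ are specified below.

Section \ref{sec:ref} brings both systems to a common form and states the theorems. In section \ref{sec:ex} we set up the approximation, prove the a priori estimates and pass to the limit. Section \ref{sec:stab} compares the solutions with regular ones and concludes the proofs.

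\subsection{Reformulation and main theorems}\label{sec:ref}

For $0<\kappa\le1$ and a function $h$ of $\sigma\in(0,1)$, put
\[
\overline h:=\int_0^1h\,d\sigma,\qquad \widetilde h:=h-\overline h,\qquad
\A h:=\int_\sigma^1s^{\kappa-1}h(s)\,ds,\qquad \B h:=\sigma^\kappa h-\A h,
\]
and let $b:=\sigma^{1-\kappa}$. By Fubini's theorem,
\begin{equation}\label{avg}
\overline{\A h}=\overline{\sigma^\kappa h},\qquad \overline{\B h}=0 .
\end{equation}
From now on, horizontal and time derivatives are taken at fixed $\sigma$.

\subsubsection*{The case of the atmosphere, $0<\kappa<1$:}
Let $m(t,x)$ be the pressure at the ground and $\sigma:=p/m$. The hydrostatic balance gives $\rho\,|dz|=m\,d\sigma$ and $z=Z+m^\kappa\A\theta$. The pressure term in \eqref{atm} becomes $\nabla z+\sigma^\kappa m^{\kappa-1}\theta\nabla m$. A vertical mixing operator $\rho^{-1}\partial_z(\rho\nu\partial_z)$ becomes $m^{-1}\ds(b^2n\,\ds)$ with $n=\nu m^{1-2\kappa}\theta^{-2}$.

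\subsubsection*{The case of the ocean, $\kappa=1$:}
Let $m(t,x)$ be the depth and $\sigma:=(z-Z)/m$. Then $dz=m\,d\sigma$ and $p=m\A\theta$. The pressure term in \eqref{oce} becomes $\nabla(m\A\theta)+\theta(\nabla Z+\sigma\nabla m)$. The operator $\partial_z(\nu\partial_z)$ becomes $m^{-1}\ds(n\,\ds)$ with $n=\nu/m$.

\subsubsection*{The common system:}
Let $w:=D\sigma$, so that $D=\dt+\nabla_v+w\ds$. On $\Omega:=\Omega_h\times(0,1)$ both models read
\begin{equation}\label{PE}
\begin{cases}
\dt m+\dv(mv)+\ds(mw)=0,\qquad \ds m=0,\\
mDv+\PP+m(fv^\perp+\Gamma)=\dv(m\St v)+\ds(b^2n_1\ds v),\\
mD\theta=k\dv(m\nabla\theta)+\ds(b^2n_2\ds\theta).
\end{cases}
\end{equation}
The right-hand sides define $m\mathcal F_v$ and $m\mathcal F_\theta$. The boundary conditions are
\begin{equation}\label{bc}
w=0,\qquad b^2n_1\ds v=0,\qquad b^2n_2\ds\theta=0\qquad\text{at }\sigma=0,1 .
\end{equation}
Here $\Gamma=\nabla Z$ for the atmosphere and $\Gamma=\theta\nabla Z$ for the ocean. The pressure force is
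\begin{equation}\label{P}
\begin{aligned}
\PP&:=m^{1+\kappa}\A\nabla\theta+(\kappa\A\theta+\sigma^\kappa\theta)\,m^\kappa\nabla m\\
&\phantom{:}=\nabla(m^{1+\kappa}\A\theta)+(\B\theta)\,m^\kappa\nabla m .
\end{aligned}
\end{equation}
As in \cite{LT}, the continuity equation splits into
\begin{equation}\label{split}
\dt m+\dv(m\overline v)=0,\qquad mw=-\int_0^\sigma\dv(m\widetilde v)\,d\sigma' .
\end{equation}

The horizontal mixing coefficients are constants satisfying
\[
\St v:=\mu\nabla v+\lambda(\nabla v)^\top,\qquad \mu>0,\quad 0\le\lambda\le\mu,\quad k>0 .
\]
This includes both the full and the symmetric gradient. Fix $0<\theta_-\le\theta_+$. The vertical coefficients $n_i=n_i(m,\theta)$ are continuous on $[0,\infty)\times[\theta_-,\theta_+]$, and for some $c,C>0$,
\begin{equation}\label{n}
n_i(0,\theta)=0,\qquad \frac{c\,m}{1+m^2}\le n_i(m,\theta)\le C(1+m).
\end{equation}
For the atmosphere, \eqref{n} includes the exact law for constant $\nu$ whenever $1<\gamma<2$, and in particular for air. For the ocean it includes $\nu=\nu_0\min\{1,m^2/m_*^2\}$, which is constant except in water shallower than an arbitrarily small $m_*>0$.

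The initial data $m_0=m_0(x)\ge0$, $v_0$, $\theta_0$ are only required to satisfy
\begin{equation}\label{data}
\|\sqrt{m_0}\|_{H^1(\Omega_h)}^2+\|\sqrt{m_0}\,v_0\|_{L^2(\Omega)}^2\le E_0<\infty,\qquad \theta_-\le\theta_0\le\theta_+ .
\end{equation}

We write $\int$ for the integral over $\Omega$, and $\iint$ for the integral over $(0,T)\times\Omega$. We look for solutions such that, for every $T$, $\theta_-\le\theta\le\theta_+$ and
\begin{equation}\label{bound}
\begin{aligned}
&\operatorname*{ess\,sup}_{0<t<T}\bigl(\|\sqrt m\|_{H^1}^2+\|\sqrt m\,v\|_{L^2}^2\bigr)
+\iint m\bigl(|\nabla v|^2+|\ds w|^2+|\nabla\theta|^2\bigr)\\
&\qquad+\iint\Bigl(b^2n_1|\ds v|^2+b^2n_2|\ds\theta|^2+\bigl|\nabla m^{(1+\kappa)/2}\bigr|^2\Bigr)\le C(E_0,T).
\end{aligned}
\end{equation}
It is understood here that $\sqrt m\,w\in L^2((0,T)\times\Omega_h;H^1_0(0,1))$ and that $mv$, $m\theta\in L^1(0,T;W^{1,1}_{\rm loc}(\Omega))$. On $\{m>0\}$, the derivatives of $v$ and $\theta$ are defined by the Leibniz rule, for instance $m\nabla v=\nabla(mv)-v\otimes\nabla m$. On the vacuum set $\{m=0\}$, these derivatives and $v,w$ are set to zero.

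Such a quadruple $(m,v,w,\theta)$, with $m=m(t,x)\ge0$, is a \emph{weak solution} of \eqref{PE}, \eqref{bc} if, for all functions $\psi$ and horizontal fields $\phi$ in $C_c^\infty([0,T)\times\overline\Omega)$,
\begin{align}
\int m_0\psi(0)+\iint mD\psi&=0,\label{w1}\\
\int m_0v_0\cdot\phi(0)+\iint mv\cdot D\phi&=\int_0^T\M(\phi)\,dt,\label{w2}\\
\int m_0\theta_0\psi(0)+\iint m\theta D\psi&=\iint\bigl(km\nabla\theta\cdot\nabla\psi+b^2n_2\ds\theta\,\ds\psi\bigr),\label{w3}
\end{align}
where
\[
\M(\phi):=\int\Bigl(m\St v:\nabla\phi+b^2n_1\ds v\cdot\ds\phi+\bigl(\PP+mfv^\perp+m\Gamma\bigr)\cdot\phi\Bigr).
\]
The rate of conversion of potential into kinetic energy is
\begin{equation}\label{conv}
\mathcal C:=\int\sigma^\kappa m^{1+\kappa}\theta\Bigl(\dv v+\ds w-\frac w\sigma\Bigr).
\end{equation}

\begin{theorem}\label{thm1}
Let $0<\kappa\le1$, and assume \eqref{n} and \eqref{data}. Then \eqref{PE}, \eqref{bc} has a weak solution on $(0,\infty)\times\Omega$. It satisfies \eqref{bound} for every $T$, and $m\in C([0,\infty);L^r(\Omega_h))$ for every $r<\infty$. For almost every $t>0$,
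\begin{equation}\label{energy}
\begin{aligned}
&\frac12\int m|v|^2(t)+\int_0^t\!\!\int\bigl(m\St v:\nabla v+b^2n_1|\ds v|^2\bigr)\\
&\qquad\le\frac12\int m_0|v_0|^2+\int_0^t\Bigl(\mathcal C-\int m\Gamma\cdot v\Bigr).
\end{aligned}
\end{equation}
\end{theorem}

A weak solution $(\hat m,\hat v,\hat w,\hat\theta)$ on $[0,T]$ is called \emph{regular} if $\hat m>0$ and $\hat m,\hat v,\hat\theta$ are $C^3$ functions of $(t,x,\sigma^\kappa)$ up to the boundary. The variable $\sigma^\kappa$ is natural because it is comparable to the distance from the boundary $\sigma=0$.

\begin{theorem}\label{thm2}
Assume in addition that $n_1,n_2$ are locally Lipschitz for $m>0$. Let $(m,v,w,\theta)$ be the solution constructed for Theorem \ref{thm1}, and let $(\hat m,\hat v,\hat w,\hat\theta)$ be any regular solution on $[0,T]$. Put
\[
d(t):=\bigl\|\sqrt m-\sqrt{\hat m}\bigr\|_{H^1}^2+\int m\bigl(|v-\hat v|^2+|\theta-\hat\theta|^2\bigr),
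\]
with $d(0)$ computed from the initial data. Then $d(t)\le Cd(0)$ for almost every $t\in(0,T)$, where $C$ depends on $E_0$, $T$, the coefficients and the regular solution. In particular, the two solutions coincide if their initial data do.
\end{theorem}

\subsection{Preliminaries}

Constants $C$ may depend on $E_0$, $T$, $\theta_\pm$ and the coefficients. They do not depend on the approximating parameters unless this is indicated. On $\Omega_h$ we use $H^1\subset L^r$ for $r<\infty$, together with
\begin{equation}\label{sob}
\|h\|_{L^2}\le C\|h\|_{W^{1,1}},\qquad \|h\|_{L^6}^6\le C\|h\|_{L^2}^2\|h\|_{H^1}^4 .
\end{equation}
On $(0,1)$, Hardy's inequality and its dual give, for $w\in H^1_0$,
\begin{equation}\label{hardy}
\|w/b\|_{L^2}\le\|w/\sigma\|_{L^2}\le2\|\ds w\|_{L^2},\qquad \|\A h\|_{L^2}\le2\|h\|_{L^2}.
\end{equation}
Also $\|\A h\|_{L^\infty}\le\kappa^{-1}\|h\|_{L^\infty}$.

Let $\HH$ be the Hilbert space of $h\in L^2(\Omega)$ with $\nabla h,\ b\,\ds h\in L^2(\Omega)$. Smooth functions are dense in $\HH$, and a bounded element can be approximated by uniformly bounded ones. Indeed, since $b$ is nondecreasing, the functions $h(x,\varepsilon+(1-\varepsilon)\sigma)\in H^1(\Omega)$ converge weakly to $h$ in $\HH$, and one can mollify them and take convex combinations. By density and \eqref{hardy}, $\int w\,\ds h=-\int h\,\ds w$ for $h\in\HH$ and $w\in L^2(\Omega_h;H^1_0(0,1))$.

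The continuity equation says that $v\cdot\nabla m+m(\dv v+\ds w)$ does not depend on $\sigma$. Since $\overline{\B\theta}=0$ and $\overline{(\A\theta)\,\ds w}=\overline{\sigma^{\kappa-1}\theta w}$, it follows that
\begin{equation}\label{work}
\int\bigl(m^{1+\kappa}(\A\theta)\dv v-(\B\theta)\,m^\kappa v\cdot\nabla m\bigr)=\mathcal C,
\end{equation}
whenever $m^\kappa|v||\nabla m|$ is integrable. For smooth $m$ and $v$, the left-hand side is $-\int\PP\cdot v$.

\begin{lemma}\label{lem:tail}
There is $C_0=C_0(\Omega_h)\ge1$ with the following property. If $Y\ge e$, $\|\sqrt m\|_{H^1(\Omega_h)}^2\le Y$ and $\Lambda\ge C_0Y\log Y$, then $\int_{\{m>\Lambda\}}m^3\le1$.
\end{lemma}
\begin{proof}
Trudinger's inequality \cite{Tr} provides $c,C>0$ such that $\int_{\Omega_h}e^{2ch^2}\le C$ whenever $\|h\|_{H^1(\Omega_h)}\le1$. On $\{m>\Lambda\}$ we have
\[
m^3\le CY^3e^{cm/Y}\le CY^3e^{-c\Lambda/Y}e^{2cm/Y}.
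\]
The integral is therefore at most $CY^{3-cC_0}$, which is at most one for large $C_0$.
\end{proof}

\begin{lemma}\label{lem:pos}
Let $U$ be a vector field on $\Omega_h$, continuous in $t$ with values in $C^\infty$. Let $m$ solve $\dt m+\dv(mU)=a\Delta m$, where $a>0$, with smooth initial value $m_0>0$. Then
\[
L^{-1}\min m_0\le m\le L\max m_0\quad\text{on }[0,T]\times\Omega_h,
\]
where $L$ depends only on $\Omega_h$, $a$, $T$ and an upper bound for $\|U\|_{L^6((0,T)\times\Omega_h)}$.
\end{lemma}
\begin{proof}
Let $y$ solve the same equation with $y(t_0)=1$. The heat semigroup satisfies $\|e^{at\Delta}\dv F\|_{L^\infty}\le Ct^{-2/3}\|F\|_{L^6}$ for $t\le1$. On $[t_0,t_0+\tau]$, Duhamel's formula and H\"older's inequality give
\[
\|y-1\|_{L^\infty}\le C\tau^{1/6}\|U\|_{L^6}\|y\|_{L^\infty}.
\]
Choose $\tau\le1$ with $C\tau^{1/6}\|U\|_{L^6}\le1/3$. Then $1/2\le y\le3/2$. By the comparison principle, $y\min m(t_0)\le m\le y\max m(t_0)$ on this interval. Finitely many such steps cover $[0,T]$.
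\end{proof}

Finally, fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For $0<\eta<1$ and a tangent vector $y$, put
\[
\chi_\eta(s):=\chi(\eta\log s),\qquad \beta_\eta(y):=\chi_\eta(|y|)\,y,\qquad e_\eta(y):=\int_0^{|y|}s\chi_\eta(s)\,ds .
\]
Then $\beta_\eta=e_\eta'$ has compact support, its derivative $\beta'_\eta$ is symmetric, and
\begin{equation}\label{beta}
|\beta_\eta'(y)-\chi_\eta(|y|)\mathrm{Id}|+|\beta_\eta''(y)|\le C\eta .
\end{equation}
As $\eta\to0$ we have $\beta_\eta(y)\to y$ and $e_\eta(y)\uparrow|y|^2/2$. These functions commute with rotations, so the chain rule holds for covariant derivatives.

\section{Approximating systems and existence theory}\label{sec:ex}

In this section we first solve a Galerkin system whose unknown is the effective velocity
\[
V:=v+a\nabla\ell,\qquad \ell:=\log m,\qquad a:=\frac{\mu+\lambda}2 .
\]
We then prove bounds independent of all parameters. A first limit gives solutions without vacuum that are driven by a small force. A second limit removes the force.

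\subsection{The approximating system}

Choose smooth $m_0^\delta>0$ and $v_0^\delta$ such that, along a sequence $\delta\to0$ in $(0,1)$,
\begin{equation}\label{appdata}
\sqrt{m_0^\delta}\to\sqrt{m_0}\ \text{ in }H^1,\qquad \sqrt{m_0^\delta}\,v_0^\delta\to\sqrt{m_0}\,v_0\ \text{ in }L^2,
\end{equation}
and almost everywhere. We may assume that they satisfy \eqref{data} with $E_0+1$ in place of $E_0$.

Let $\mathfrak C$ be the space of horizontal fields that are $C^1$ in $(x,\sigma^\kappa)$ up to the boundary, with norm $\sup(|\phi|+|\nabla\phi|+b|\ds\phi|)$. It contains $C^1(\overline\Omega)$. Let $X_1\subset X_2\subset\cdots$ be finite-dimensional spaces of fields that are smooth in $(x,\sigma^\kappa)$, with union dense in $\mathfrak C$.

Given $V\in C([0,T];X_N)$, define $m,v,w$ by
\begin{equation}\label{g1}
\begin{gathered}
\dt m+\dv(m\overline V)=a\Delta m,\qquad m(0)=m_0^\delta,\\
v:=V-a\nabla\ell,\qquad mw:=-\int_0^\sigma\dv(m\widetilde V)\,d\sigma'.
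\end{gathered}
\end{equation}
The function $m$ is positive, smooth in $x$ and $C^1$ in $t$. Since $m$ does not depend on $\sigma$, we have $\widetilde v=\widetilde V$ and $m\overline v=m\overline V-a\nabla m$. Thus \eqref{g1} is exactly \eqref{split}, and the continuity equation holds with no error term.

We require that $\theta\in L^2(0,T;\HH)\cap H^1(0,T;\HH')$ satisfy \eqref{w3}, with data $m_0^\delta,\theta_0$, and that
\begin{equation}\label{g2}
\int mDv\cdot\phi+\M(\phi)+\delta\int|V|^4V\cdot\phi=0\qquad\text{for all }\phi\in X_N .
\end{equation}
The initial value $V(0)$ is the orthogonal projection of $v_0^\delta+a\nabla\log m_0^\delta$ onto $X_N$, in $L^2(\Omega)$ with weight $m_0^\delta$.

\begin{proposition}\label{prop:local}
This system has a solution on an interval $[0,\tau]$, with $V$ Lipschitz in time and $\theta_-\le\theta\le\theta_+$. The time $\tau$ depends only on $N$, $\delta$ and upper bounds for $|V(0)|$, $\|m(0)\|_{H^4}$ and $\|1/m(0)\|_{L^\infty}$.
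\end{proposition}
\begin{proof}
Let $\mathfrak X$ be the closed convex set of pairs
\[
(V^o,\theta^o)\in C([0,\tau];X_N)\times L^2((0,\tau)\times\Omega)
\]
with $|V^o-V(0)|\le1$ and $\theta_-\le\theta^o\le\theta_+$. Define $m,v,w$ from $V^o$ by \eqref{g1}. For $\tau\le1$, linear estimates bound $m$ in $H^4\subset C^2$ and away from zero, and $|w|\le C\sigma\le Cb$. In this proof the constants may depend on the quantities listed in the statement.

Consider the third equation of \eqref{PE} with coefficient $n_2(m,\theta^o)$. After division by $m$, it is a linear parabolic equation whose bilinear form is bounded on $\HH$ and satisfies G\aa rding's inequality. It therefore has a unique variational solution $\theta$, bounded in $L^2(0,\tau;\HH)\cap H^1(0,\tau;\HH')$. Testing the undivided equation with $(\theta-\theta_+)_+$ and $(\theta_--\theta)_+$ gives $\theta_-\le\theta\le\theta_+$.

By the continuity equation, \eqref{g2} is equivalent to
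\[
\frac d{dt}\int mV\cdot\phi=\int\bigl(mv\cdot D\phi-a\,\dt m\dv\phi-\delta|V|^4V\cdot\phi\bigr)-\M(\phi).
\]
Evaluate the right-hand side at $(V^o,\theta^o)$, using the second form of \eqref{P} and moving the gradient onto $\phi$. The result is bounded uniformly on $\mathfrak X$. Integrate in time and invert the positive definite mass matrix. This defines $V$, with a uniform Lipschitz constant.

For small $\tau$, the map $(V^o,\theta^o)\mapsto(V,\theta)$ sends $\mathfrak X$ into itself. Its image is relatively compact by the Arzel\`a--Ascoli theorem, the Aubin--Lions lemma \cite{Simon} on each set $\{\sigma>\varepsilon\}$, and the uniform bound for $\theta$. The map is continuous by this compactness and the uniqueness for the linear problems. Schauder's theorem gives a fixed point.
\end{proof}

\subsection{A priori estimates for the approximating system}

\begin{proposition}\label{prop:est}
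The solution of Proposition \ref{prop:local} extends to $[0,\infty)$. For every $T$ it satisfies \eqref{bound} and $\delta\iint|V|^6\le C$, uniformly in $N$ and $\delta$.
\end{proposition}

We derive the estimates first and give the proof at the end of this subsection. Note that $\int m$ is constant, and that $\frac d{dt}\int mh=\int mDh$.

\medskip\noindent{\bf The estimate for $\theta$}\par\noindent
Testing the equation for $\theta$ with $\theta$ gives
\begin{equation}\label{G}
\int_0^T\mathcal G\,dt\le\frac{\theta_+^2}2\int m_0^\delta\le C,\qquad
\mathcal G:=\int\bigl(km|\nabla\theta|^2+b^2n_2|\ds\theta|^2\bigr).
\end{equation}

\medskip\noindent{\bf The entropy balance}\par\noindent
Take the gradient of the continuity equation and use the Ricci identity $\nabla\dv Y=\dv(\nabla Y)^\top-KY$ with $Y=mv$. This gives
\begin{equation}\label{gradl}
mD\nabla\ell+\dv\bigl(m(\nabla v)^\top\bigr)+m\nabla\ds w=Kmv .
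\end{equation}
Let $\mathcal K:=\frac12\int m(|V|^2+a^2|\nabla\ell|^2)$. It is comparable to $\int(m|v|^2+|\nabla\sqrt m|^2)$, and
\[
\frac{d\mathcal K}{dt}=\int mDv\cdot V+a\int mD\nabla\ell\cdot(v+2a\nabla\ell)=:I_1+I_2 .
\]
The field $V$ is admissible in \eqref{g2}, and $\ds V=\ds v$. Hence
\begin{align*}
I_1\le{}&-\int m\St v:(\nabla v+a\nabla^2\ell)-\int\bigl(b^2n_1|\ds v|^2+\delta|V|^6\bigr)\\
&-\int\PP\cdot V+C(1+\mathcal K).
\end{align*}
Since $\overline{\ds w}=0$, the continuity equation gives
\[
-\int m\nabla\ds w\cdot(v+2a\nabla\ell)=\int\ds w\,\dv(mv)=-\int m|\ds w|^2 .
\]
Therefore, by \eqref{gradl},
\[
I_2\le a\int m(\nabla v)^\top:(\nabla v+2a\nabla^2\ell)-a\int m|\ds w|^2+C\mathcal K .
\]
The terms containing $\nabla^2\ell$ cancel in $I_1+I_2$, because $\nabla^2\ell$ is symmetric and $\mu+\lambda=2a$. Moreover,
\[
\St v:\nabla v-a(\nabla v)^\top:\nabla v\ge(\mu-|\lambda-a|)|\nabla v|^2=a|\nabla v|^2 .
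\]

It remains to treat the pressure. For $\Lambda\ge0$ define the coupling term
\[
\X_\Lambda:=\int_{\{m>\Lambda\}}\sigma^\kappa m^\kappa\,\nabla\theta\cdot\nabla m .
\]
We have $-\int\PP\cdot v=\mathcal C$ by \eqref{work}. Also $\kappa\A\theta+\sigma^\kappa\theta\ge\theta_-$, so \eqref{P} and \eqref{avg} give
\[
\int\PP\cdot\nabla\ell\ge\X_0+\theta_-\int m^{\kappa-1}|\nabla m|^2 .
\]
Altogether,
\begin{equation}\label{K}
\frac{d\mathcal K}{dt}+\D+a\X_0\le\mathcal C+C(1+\mathcal K),
\end{equation}
where
\[
\D:=\int\Bigl(am|\nabla v|^2+am|\ds w|^2+b^2n_1|\ds v|^2+a\theta_-m^{\kappa-1}|\nabla m|^2+\delta|V|^6\Bigr).
\]

\medskip\noindent{\bf The truncated potential energy}\par\noindent
For $\Lambda\ge0$ let
\[
g_\Lambda(m):=\kappa^{-1}(m^\kappa-\Lambda^\kappa)_+,\qquad \J_\Lambda:=\int\sigma^\kappa m\,g_\Lambda(m)\,\theta .
\]
Up to the contribution of the topography, $\J_0$ is the total potential energy. The function $\sigma^\kappa g_\Lambda(m)$ is Lipschitz in $(t,x)$. It takes values in $\HH$, since $b\,\ds\sigma^\kappa=\kappa$. We may therefore use it as a test function in the equation for $\theta$. As $Dm=-m(\dv v+\ds w)$, we obtain
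\begin{equation}\label{J}
\frac{d\J_\Lambda}{dt}+k\X_\Lambda=\mathcal Y_\Lambda-\kappa\int b\,n_2\,g_\Lambda(m)\,\ds\theta,
\end{equation}
where
\[
\mathcal Y_\Lambda:=\int_{\{m>\Lambda\}}\sigma^\kappa m\theta\Bigl(\kappa g_\Lambda(m)\frac w\sigma-m^\kappa(\dv v+\ds w)\Bigr).
\]
In particular $\mathcal Y_0=-\mathcal C$.

Put $\E:=1+\mathcal K+\J_0$, and let $\Lambda\ge1$. Add \eqref{K} to \eqref{J} at level $0$, and subtract $(a+k)/k$ times \eqref{J} at level $\Lambda$. The conversion term $\mathcal C$ cancels, and so does the part of the coupling term on $\{m>\Lambda\}$:
\begin{align*}
\frac d{dt}\Bigl(\E-\frac{a+k}k\J_\Lambda\Bigr)+\D\le{}& C\E+(a+k)|\X_0-\X_\Lambda|\\
&+C|\mathcal Y_\Lambda|+C\int b\,n_2m^\kappa|\ds\theta| .
\end{align*}
We estimate the last three terms using Young's inequality, \eqref{hardy}, \eqref{n}, \eqref{sob} and $\kappa\le1$:
\begin{align*}
(a+k)|\X_0-\X_\Lambda|&\le\tfrac14\D+C\int_{\{m\le\Lambda\}}m^{1+\kappa}|\nabla\theta|^2\le\tfrac14\D+C\Lambda\mathcal G,\\
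C|\mathcal Y_\Lambda|&\le\tfrac14\D+C\int_{\{m>\Lambda\}}m^3,\\
\int b\,n_2m^\kappa|\ds\theta|&\le C\mathcal G^{1/2}\Bigl(1+\int m^3\Bigr)^{1/2}\le C\mathcal G^{1/2}\E .
\end{align*}
Consequently, with $C$ independent of $\Lambda\ge1$,
\begin{equation}\label{main}
\begin{gathered}
\frac d{dt}\Bigl(\E-\frac{a+k}k\J_\Lambda\Bigr)+\frac12\D\le C(1+\mathcal G)(\E+\Lambda)+C\int_{\{m>\Lambda\}}m^3,\\
0\le\J_\Lambda\le\frac C\Lambda\int_{\{m>\Lambda\}}m^3 .
\end{gathered}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:est}]
Work on the part of $[0,T]$ where the solution exists. We have $\E(0)\le C$. For $2^j>\E(0)$, let $t_j$ be the first time at which $\E=2^j$, if there is one.

Suppose that $t_{j+1}$ exists. On $[0,t_{j+1}]$ we have $\|\sqrt m\|_{H^1}^2\le C2^j$. By Lemma \ref{lem:tail}, there is a constant $\Lambda_j\le Cj2^j$ such that $\int_{\{m>\Lambda_j\}}m^3\le1$ on this interval. Integrating \eqref{main} over $[t_j,t_{j+1}]$ with $\Lambda=\Lambda_j$ gives
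\[
2^j\le C+Cj2^j\int_{t_j}^{t_{j+1}}(1+\mathcal G)\,dt .
\]
Thus $\int_{t_j}^{t_{j+1}}(1+\mathcal G)\,dt\ge c/j$ for all $j\ge j_0$, where $c$ and $j_0$ do not depend on $N,\delta$. The sum of these integrals is bounded by \eqref{G}, whereas $\sum1/j$ diverges. Hence $j$ is bounded uniformly, that is, $\E\le C$.

Integrating \eqref{main} once more, with $\Lambda=1$, gives $\int\D\,dt\le C$. Together with \eqref{G}, this proves the stated bounds.

For fixed $N$ and $\delta$, the bound for $\iint|V|^6$ controls $\overline V$ in $L^6_tC^5_x$, since $X_N$ is finite-dimensional. Linear estimates for \eqref{g1} then bound $\|m\|_{H^4}$ and $\|1/m\|_{L^\infty}$, and the bound for $\E$ controls $|V(t)|$. Proposition \ref{prop:local} can therefore be iterated with a uniform step up to time $T$, which is arbitrary.
\end{proof}

\subsection{Existence theory}

The two limits $N\to\infty$ and $\delta\to0$ share one compactness argument. Subsequences are not relabelled, and a diagonal argument makes them independent of $T$.

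\begin{lemma}\label{lem:comp}
Let $(m_j,v_j,w_j,\theta_j)$ satisfy $\theta_-\le\theta_j\le\theta_+$ and \eqref{bound} uniformly. Assume the following.
\begin{itemize}
\item They satisfy \eqref{w1} and \eqref{w3}, with the same $\theta_0$ and with initial masses converging in $L^1$.
\item For each $j$, the functions $m_j$ and $1/m_j$ are bounded, and $v_j,\theta_j\in L^2(0,T;\HH)$.
\item The functions $t\mapsto\int m_jv_j\cdot\phi$ are equicontinuous for each $\phi$ in a dense subset of $L^3(\Omega)$.
\end{itemize}
Then, along a subsequence, there is a quadruple $(m,v,w,\theta)$ satisfying \eqref{bound}, \eqref{w1} and \eqref{w3}, such that:
\begin{enumerate}
\item[(i)] $m_j\to m$ in $C([0,T];L^r)$ for all $r<\infty$, and $(v_j,\theta_j,\A\theta_j)\to(v,\theta,\A\theta)$ almost everywhere on $\mathcal O:=\{m>0\}$.
\item[(ii)] Each sequence $G_j$ in the list
\begin{gather*}
1,\quad\nabla\sqrt{m_j},\quad\sqrt{m_j}\,\bigl(v_j,\ w_j,\ \ds w_j,\ \nabla v_j,\ \nabla\theta_j,\ \A\nabla\theta_j\bigr),\\
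b\sqrt{n_1(m_j,\theta_j)}\,\ds v_j,\qquad b\sqrt{n_2(m_j,\theta_j)}\,\ds\theta_j
\end{gather*}
converges weakly in $L^2(\mathcal O)$ to the corresponding expression $G$.
\item[(iii)] Let $c(m,\theta)$ be continuous, of polynomial growth, and zero for $m=0$. Let $h_j$ be uniformly bounded, with $h_j\to h$ almost everywhere on $\mathcal O$. Then $c(m_j,\theta_j)h_jG_j\rightharpoonup c(m,\theta)hG$ in $L^1((0,T)\times\Omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{bound} and \eqref{split}, $m_j$ is bounded in $L^\infty_t(W^{1,3/2}\cap L^r)$ for all $r<\infty$, and $\dt m_j$ is bounded in $L^\infty_tW^{-1,3/2}$. The Aubin--Lions lemma and interpolation give the convergence of $m_j$.

The momenta $m_jv_j$ are bounded in $L^\infty_tL^{3/2}$. By equicontinuity, a subsequence converges in $C([0,T];L^{3/2}_{\rm weak})$, and hence in $C([0,T];H^{-2})$. Moreover,
\[
\nabla(m_jv_j)=m_j\nabla v_j+2\sqrt{m_j}\,v_j\otimes\nabla\sqrt{m_j},\qquad
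\ds(m_jv_j)=\frac{m_j}{\sqrt{n_1}}\sqrt{n_1}\,\ds v_j,
\]
and $m/\sqrt{n_1}\le C(m^{1/2}+m^{3/2})$ by \eqref{n}. Thus $m_jv_j$ is bounded in $L^2_tW^{1,1}(\{\sigma>\varepsilon\})$ for each $\varepsilon>0$. Since $W^{1,1}\Subset L^1\subset H^{-2}$, the momenta converge strongly in $L^1$ on these sets. By the $L^{3/2}$ bound they converge in $L^1((0,T)\times\Omega)$.

The limit vanishes outside $\mathcal O$, by the Cauchy--Schwarz inequality, so it can be written as $mv$. The same argument applies to $m_j\theta_j$, whose equicontinuity follows from \eqref{w3}. We set $\theta=\theta_-$ outside $\mathcal O$. Since $\mathcal O$ is a union of vertical columns, dominated convergence gives $\A\theta_j\to\A\theta$ on $\mathcal O$. This proves (i).

Extract weak $L^2$ limits of the $G_j$. By Vitali's theorem, $c(m_j,\theta_j)h_j$ converges strongly in $L^2$ to a function that vanishes outside $\mathcal O$. Hence (iii) holds with $G$ denoting the weak limit, and it remains to identify these limits on $\mathcal O$.

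The limits of $\nabla\sqrt{m_j}$ and $\sqrt{m_j}\,v_j$ are determined by (i). We define $\sqrt m\,w$ on $\mathcal O$ as the weak limit of $\sqrt{m_j}\,w_j$ in $L^2_{t,x}H^1_0(0,1)$. Let $\mathbb G$ be the weak limit of $\sqrt{m_j}\nabla v_j$. Applying (iii) to the chain rule for $m_j\beta_\eta(v_j)$ gives
\[
\nabla\bigl(m\beta_\eta(v)\bigr)=\sqrt m\,\beta_\eta'(v)\mathbb G+2\sqrt m\,\beta_\eta(v)\otimes\nabla\sqrt m .
\]
As $\eta\to0$, dominated convergence yields $\nabla(mv)=\sqrt m\,\mathbb G+v\otimes\nabla m$. Thus $\mathbb G=\sqrt m\nabla v$ on $\mathcal O$. The other derivatives are identified by applying (iii) directly to $\nabla(m_j\theta_j)$, $b\,\ds(m_jv_j)$ and $b\,\ds(m_j\theta_j)$. The term with $\A$ follows from \eqref{hardy}.

Finally, \eqref{bound} follows by lower semicontinuity, and every space-time integrand in \eqref{w1}, \eqref{w3} is covered by (iii).
\end{proof}

\subsubsection{The case with a small force but no vacuum}

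\begin{proposition}\label{prop:forced}
For each $\delta$ there are a quadruple $(m,v,w,\theta)$ and a field $F$ such that, for every $T$,
\[
C_\delta^{-1}\le m\le C_\delta,\qquad v,\theta\in L^2(0,T;\HH),\qquad \|F\|_{L^{6/5}((0,T)\times\Omega)}\le C\delta^{1/6}.
\]
The bound \eqref{bound} holds uniformly in $\delta$. The identities \eqref{w1}--\eqref{w3} hold with data $(m_0^\delta,v_0^\delta,\theta_0)$ and with $\M(\phi)$ replaced by $\M_F(\phi):=\M(\phi)+\int F\cdot\phi$.
\end{proposition}
\begin{proof}
Fix $\delta$ and index the approximate solutions by $N$. Since $V_N$ is bounded in $L^6$, Lemma \ref{lem:pos} gives $C_\delta^{-1}\le m_N\le C_\delta$. Hence $v_N$ and $\theta_N$ are bounded in $L^\infty_tL^2\cap L^2_t\HH$. The fields $\delta|V_N|^4V_N$ have $L^{6/5}$ norm at most $C\delta^{1/6}$, and we let $F$ be a weak limit.

For $\phi\in X_i$ and $N\ge i$, \eqref{g2} shows that $\frac d{dt}\int m_Nv_N\cdot\phi$ is bounded in $L^{6/5}(0,T)$. Lemma \ref{lem:comp} therefore applies.

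On $\{\sigma>\varepsilon\}$, the sequence $v_N$ is bounded in $L^\infty_tL^2\cap L^2_tH^1\subset L^{10/3}$. Near $\sigma=0$ we use $v_N=V_N-a\nabla\ell_N$. The first term is bounded in $L^6$. The second is bounded in $L^2$ and independent of $\sigma$. Thus
\[
\iint_{\{\sigma<\varepsilon\}}|v_N|^2\le C_\delta\,\varepsilon^{2/3}.
\]
Together with almost everywhere convergence, this gives $v_N\to v$ strongly in $L^2$.

The convective terms now converge, by \eqref{hardy}, and the other terms are covered by Lemma \ref{lem:comp}. Also $v_N(0)\to v_0^\delta$ in $L^2$. We obtain the momentum identity for test fields with values in $X_i$, and by density for all test fields.
\end{proof}

When $\delta\to0$, the bound \eqref{bound} does not exclude concentration of $m|v|^2$. The following identities allow us to pass to the limit nevertheless.

\begin{lemma}\label{lem:ren}
The solutions of Proposition \ref{prop:forced} satisfy, for every test field $\phi$ and almost every $t$,
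\begin{gather}
\int m_0^\delta\beta_\eta(v_0^\delta)\cdot\phi(0)+\iint m\beta_\eta(v)\cdot D\phi=\int_0^T\M_F\bigl(\beta_\eta'(v)\phi\bigr)\,dt,\label{r1}\\
\int m\,e_\eta(v)(t)+\int_0^t\M_F\bigl(\beta_\eta(v)\bigr)=\int m_0^\delta e_\eta(v_0^\delta).\label{r2}
\end{gather}
\end{lemma}
\begin{proof}
The Sobolev inequality on $\Omega_h$ gives $v\in L^2_{t,\sigma}L^4_x$. We also have $\nabla m\in L^\infty_tL^2_x$, and so $\dt m=-\dv(m\overline v)\in L^2_tL^{4/3}_x$. The function $1/m$ has the same regularity.

Both $m$ and $1/m$ may be used as multipliers of test fields. Indeed, test the momentum identity with $\zeta(t,x)\phi$ and integrate in $\sigma$. The coefficients of $\zeta$, $\nabla\zeta$ and $\dt\zeta$ lie in $L^1$, $L^1_tL^2_x$ and $L^2_tL^4_x$, respectively. Hence we can mollify $\zeta=m^{\pm1}$ and pass to the limit.

Take $\zeta=1/m$, use $Dm=-m(\dv v+\ds w)$, and integrate by parts. This gives
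\begin{equation}\label{nc}
\int v_0^\delta\cdot\phi(0)+\iint v\cdot\dt\phi=\iint(\nabla_vv+w\ds v)\cdot\phi+\int_0^T\M_F(\phi/m)\,dt .
\end{equation}
By \eqref{hardy}, $w\ds v\in L^1$. The right-hand side therefore has the form
\[
\iint\bigl(A_1:\nabla\phi+A_2\cdot b\,\ds\phi+A_3\cdot\phi\bigr),\qquad A_1,A_2\in L^2,\quad A_3\in L^1 .
\]

For $t<0$, extend $v$ by $v_0^\delta$, extend the $A_i$ by zero, and extend $\phi$ smoothly with compact support. Mollify in time only, and denote the result by a superscript $\varepsilon$. By density, the mollified equation may be tested at each time with any element of $\HH\cap L^\infty$. We choose $\beta_\eta'(v^\varepsilon)\phi$.

As $\varepsilon\to0$, we have $v^\varepsilon\to v$ in $L^2_t\HH$, locally in time. Along a subsequence, $\beta'_\eta(v^\varepsilon)\phi$ converges to $\beta_\eta'(v)\phi$ in $L^2_t\HH$ and boundedly almost everywhere. The $A_i^\varepsilon$ converge strongly in their spaces. Hence
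\begin{align*}
&\int\beta_\eta(v_0^\delta)\cdot\phi(0)+\iint\beta_\eta(v)\cdot\dt\phi\\
&\qquad=\iint\bigl((\nabla_v+w\ds)\beta_\eta(v)\bigr)\cdot\phi+\int_0^T\M_F\bigl(\beta_\eta'(v)\phi/m\bigr)\,dt .
\end{align*}
Replace $\phi$ by $m\phi$, which is justified as before. Integration by parts and the continuity equation give \eqref{r1}.

The same argument with the test field $\psi\beta_\eta(v^\varepsilon)$ gives the corresponding identity for $e_\eta(v)$. Taking $\psi$ to depend only on $t$ in that identity yields \eqref{r2}.
\end{proof}

\subsubsection{The case with vacuum but no force}

\begin{proposition}\label{prop:limit}
As $\delta\to0$, a subsequence of the solutions $(m_\delta,v_\delta,w_\delta,\theta_\delta)$ of Proposition \ref{prop:forced} converges in the sense of Lemma \ref{lem:comp}. The limit is a weak solution with data $(m_0,v_0,\theta_0)$, and it satisfies \eqref{energy}.
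\end{proposition}
\begin{proof}
For smooth $\phi$, the momentum identity bounds $\frac d{dt}\int m_\delta v_\delta\cdot\phi$ in $L^{6/5}(0,T)$. Lemma \ref{lem:comp} applies, and only \eqref{w2} and \eqref{energy} remain to be proved.

Fix $\eta$ and consider \eqref{r1}. By \eqref{beta} and \eqref{bound}, the terms in which a derivative falls on $\beta_\eta'(v_\delta)$ are bounded by $C\eta\|\phi\|_{L^\infty}$. The term with $F$ tends to zero, and the initial term converges by \eqref{appdata}. All other terms are covered by Lemma \ref{lem:comp}(iii). For the pressure this is seen from
\[
\PP_\delta=m_\delta^{1/2+\kappa}\Bigl(\sqrt{m_\delta}\,\A\nabla\theta_\delta+2(\kappa\A\theta_\delta+\sigma^\kappa\theta_\delta)\nabla\sqrt{m_\delta}\Bigr).
\]
The limit therefore satisfies
\begin{align*}
&\Bigl|\int m_0\beta_\eta(v_0)\cdot\phi(0)+\iint\Bigl(m\beta_\eta(v)\cdot D\phi-m\St v:\beta_\eta'(v)\nabla\phi\\
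&\qquad-b^2n_1\ds v\cdot\beta_\eta'(v)\ds\phi-(\PP+mfv^\perp+m\Gamma)\cdot\beta_\eta'(v)\phi\Bigr)\Bigr|\le C\eta\|\phi\|_{L^\infty}.
\end{align*}
We have $|\beta_\eta(v)|\le|v|$ and $|\beta_\eta'|\le C$, and both $m|v|^2$ and $m|v||w|$ are integrable. Dominated convergence as $\eta\to0$ gives \eqref{w2}.

In \eqref{r2} the Coriolis term vanishes. We use \eqref{beta} in the viscous terms and the second form of \eqref{P} in the pressure term. The quadratic form $\St v:\nabla v$ is nonnegative, so we may restrict the dissipation to $\mathcal O$ and use weak lower semicontinuity there. With Fatou's lemma and Lemma \ref{lem:comp}, we obtain for almost every $t$
\begin{align*}
&\int m\,e_\eta(v)(t)+\int_0^t\!\!\int\chi_\eta(|v|)\bigl(m\St v:\nabla v+b^2n_1|\ds v|^2\bigr)\le\frac12\int m_0|v_0|^2+C\eta\\
&\qquad+\int_0^t\!\!\int\Bigl(m^{1+\kappa}(\A\theta)\operatorname{tr}\bigl(\beta_\eta'(v)\nabla v\bigr)-\bigl((\B\theta)\,m^\kappa\nabla m+m\Gamma\bigr)\cdot\beta_\eta(v)\Bigr).
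\end{align*}

To let $\eta\to0$ we need $m^\kappa|v||\nabla m|\in L^1$. By \eqref{bound}, $mv\in L^2_{t,\sigma}W^{1,1}_x$. Hence $mv\in L^2$ by \eqref{sob}, and
\[
m^\kappa|v||\nabla m|\le C(\sqrt m+m)\,|v|\,\bigl|\nabla m^{(1+\kappa)/2}\bigr|\in L^1 .
\]
Monotone convergence on the left, dominated convergence on the right, and \eqref{work} give \eqref{energy}.
\end{proof}

\section{Stability of regular solutions and weak-strong uniqueness}\label{sec:stab}

\subsection{The relative entropy estimate}

We compare a regular solution with the approximate solutions of Proposition \ref{prop:est}, for which all the computations below are justified. In this section the $n_i$ are locally Lipschitz for $m>0$, and constants may depend on the regular solution.

\begin{proposition}\label{prop:rel}
Let $d_N$ be the distance $d$ of Theorem \ref{thm2}, evaluated on the approximate solution with parameters $N,\delta$. Then
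\[
\limsup_{N\to\infty}\,\sup_{[0,T]}d_N\le C\Bigl(\lim_{N\to\infty}d_N(0)+\delta^{1/6}\Bigr).
\]
\end{proposition}
\begin{proof}
Let $\hat\ell=\log\hat m$ and $\hat V=\hat v+a\nabla\hat\ell$. We mark differences by a star, as in $v_*=v-\hat v$. Define
\begin{align*}
\E_*&:=\frac12\int m\bigl(|V_*|^2+a^2|\nabla\ell_*|^2+\theta_*^2\bigr)+\Bigl(\int m_*\Bigr)^2,\\
\D_*&:=\int\Bigl(am|\nabla v_*|^2+am|\ds w_*|^2+km|\nabla\theta_*|^2\\
&\hspace{4em}+b^2n_1|\ds v_*|^2+b^2n_2|\ds\theta_*|^2\Bigr).
\end{align*}
The last term of $\E_*$ is constant in time. We call a quantity \emph{negligible} if its absolute value is at most $\varepsilon\D_*+C_\varepsilon\E_*$ for every $\varepsilon>0$.

\medskip\noindent{\bf Estimates for the coefficients}\par\noindent
Let $r=(m/\hat m)^{1/2}$. Then $m|\nabla\ell_*|^2=4\hat m|\nabla r|^2$ and $\int\hat m(r^2-1)=\int m_*$. Since $r\ge0$, Poincar\'e's inequality gives $\|r-1\|_{H^1}^2\le C\E_*$. Also $\|r\|_{H^1}\le C$ by \eqref{bound}. It follows that $\E_*$ is comparable to $d_N$, and that
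\begin{equation}\label{s1}
\int(1+m)^3m_*^2\le C\E_*,\qquad \int_{\{m>\Lambda\}}m^3\le C\E_*\quad\text{for }\Lambda\ge1+2\max\hat m .
\end{equation}

Put $q_i:=n_i(m,\theta)-m\,n_i(\hat m,\hat\theta)/\hat m$. Where $\hat m/2\le m\le2\hat m$, we have $q_i^2/n_i\le C(m_*^2+m\theta_*^2)$. Elsewhere $|m_*|\ge c$, and $q_i^2/n_i\le C(1+m)^3$ by \eqref{n}. Hence
\begin{equation}\label{s2}
\int q_i^2/n_i\le C\E_* .
\end{equation}

Next, \eqref{sob} and \eqref{bound} give, on each horizontal surface and for $s=1,\frac32,2$,
\[
\|m^sv_*\|_{L^2(\Omega_h)}\le C\|\sqrt m\,\nabla v_*\|_{L^2(\Omega_h)}+C\|m^{s-1/2}v_*\|_{L^2(\Omega_h)} .
\]
Therefore $\int m^4|v_*|^2\le C(\D_*+\E_*)$. Since $m^{1+2\kappa}\le\varepsilon m^4+C_\varepsilon m$,
\begin{equation}\label{s3}
\int m^{1+2\kappa}|v_*|^2\quad\text{is negligible.}
\end{equation}

\medskip\noindent{\bf The equations for the differences}\par\noindent
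Let $\mathcal R(\phi):=\int mDv\cdot\phi+\M(\phi)$ be the residual of the momentum equation. Multiply the equations of the regular solution, including its version of \eqref{gradl}, by $m/\hat m$, and subtract. In the weak sense,
\begin{align*}
&mDv_*-\dv(m\St v_*)-\ds\bigl(b^2n_1\ds v_*+b^2q_1\ds\hat v\bigr)+\Pi=mR_1+\mathcal R,\\
&mD\nabla\ell_*+\dv\bigl(m(\nabla v_*)^\top\bigr)+m\nabla\ds w_*=mR_2,\\
&mD\theta_*-k\dv(m\nabla\theta_*)-\ds\bigl(b^2n_2\ds\theta_*+b^2q_2\ds\hat\theta\bigr)=mR_3 .
\end{align*}
Here
\begin{gather*}
\Pi:=m^{1+\kappa}\bigl(\A\nabla\theta_*+(\kappa\A\theta+\sigma^\kappa\theta)\nabla\ell_*\bigr),\\
|R_i|\le C\bigl(|v_*|+|\nabla\ell_*|+|w_*|/b+|\theta_*|+|\A\theta_*|+|m_*|\bigr).
\end{gather*}
To obtain the bound for $R_i$, note that the material derivatives differ by $\nabla_{v_*}+w_*\ds$, and that $b\,\ds\hat v$ and $b\,\ds\hat\theta$ are bounded. We have also used $|m^\kappa-\hat m^\kappa|\le C|m_*|$ and
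\[
m^{-1}\dv(mY)-\hat m^{-1}\dv(\hat mY)=Y\nabla\ell_* .
\]
By \eqref{hardy} and \eqref{s1}, $\int m|R_i|^2\le C(\E_*+\D_*)$.

Test the three equations with $V_*$, $a(v_*+2a\nabla\ell_*)$ and $\theta_*$, respectively. The terms containing $R_i$ are negligible. So are the terms containing $q_i$, by \eqref{s2}, and $\int\Pi\cdot v_*$, by \eqref{s3}. The terms containing $\nabla^2\ell_*$ cancel as in the derivation of \eqref{K}. By the two continuity equations, the function
\[
\dv(mv_*)+m\ds w_*+m\hat v\cdot\nabla\ell_*
\]
is independent of $\sigma$. Thus $\int\ds w_*\dv(mv_*)$ equals $-\int m|\ds w_*|^2$ up to a negligible term. Discarding the nonnegative part of $\int\Pi\cdot\nabla\ell_*$ that is quadratic in $\nabla\ell_*$, we find
\begin{equation}\label{s4}
\frac{d\E_*}{dt}+\frac12\D_*+a\int\sigma^\kappa m^{1+\kappa}\nabla\theta_*\cdot\nabla\ell_*\le C\E_*+\mathcal R(V_*).
\end{equation}

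\medskip\noindent{\bf The coupling term}\par\noindent
By \eqref{main} and \eqref{s1}, we can fix $\Lambda\ge1+2\max\hat m$ so large that $\frac ak\J_\Lambda\le\frac12\E_*$. The part of the integral in \eqref{s4} over $\{m\le\Lambda\}$ is negligible. The part over $\{m>\Lambda\}$ differs from $\X_\Lambda$ by at most
\[
C\int_{\{m>\Lambda\}}m^{1+\kappa}\bigl(1+|\nabla\theta_*|+|\nabla\ell_*|\bigr),
\]
which is negligible by \eqref{s1}. The right-hand side of \eqref{J} is also an integral over $\{m>\Lambda\}$. It is negligible for the same reason, once the derivatives of $v,w,\theta$ are split into their regular and starred parts. Subtracting $a/k$ times \eqref{J} from \eqref{s4} gives
\begin{equation}\label{s5}
\frac d{dt}\Bigl(\E_*-\frac ak\J_\Lambda\Bigr)\le C\E_*+\mathcal R(V)-\mathcal R(\hat V).
\end{equation}

\medskip\noindent{\bf The residual}\par\noindent
By \eqref{g2}, $\mathcal R(V)=-\delta\int|V|^6\le0$. For $\phi\in C^1([0,T];\mathfrak C)$,
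\[
\int_0^t\mathcal R(\phi)=\Bigl[\int mv\cdot\phi\Bigr]_0^t+\int_0^t\Bigl(\M(\phi)-\int mv\cdot D\phi\Bigr).
\]
By \eqref{bound} and \eqref{hardy}, this is bounded by $C\|\phi\|_{C^1([0,T];\mathfrak C)}$. If $\phi$ takes values in $X_N$, it is also bounded by $C\delta^{1/6}\|\phi\|_{L^\infty}$, in view of \eqref{g2}. Approximating $\hat V$ by such fields, we obtain
\[
\limsup_{N\to\infty}\,\sup_{t\le T}\Bigl|\int_0^t\mathcal R(\hat V)\Bigr|\le C\delta^{1/6}.
\]
The proposition follows by integrating \eqref{s5} and applying Gr\"onwall's inequality.
\end{proof}

\subsection{Proofs of the main theorems}

Proposition \ref{prop:limit} and Lemma \ref{lem:comp} prove Theorem \ref{thm1}.

For Theorem \ref{thm2}, observe that $d(t)$ is lower semicontinuous, for almost every $t$, under the convergence of Lemma \ref{lem:comp}. This follows from Fatou's lemma and the weak convergence of $\sqrt{m_j}(t)$ in $H^1$. The initial distances converge to $d(0)$ by \eqref{appdata}. Letting $N\to\infty$ and then $\delta\to0$ in Proposition \ref{prop:rel} gives $d(t)\le Cd(0)$. If $d(0)=0$, then $m=\hat m>0$, $v=\hat v$ and $\theta=\hat\theta$, and $w=\hat w$ by \eqref{split}. \qed

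\end{document}
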